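\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\St}{\mathbb S}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[The critical exponent of the three-colour model]
{The critical exponent of the three-colour model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-colour model at its critical point, that is, a uniformly random proper three-colouring of the square lattice. We prove that the correlation between the colours of two sites at distance $r$ is bounded above and below by constant multiples of $r^{-1/3}$, as predicted by den Nijs, Nightingale and Schick. The proof constructs half-infinite transfer matrices as bounded operators and applies the maximum principle in the spectral parameter. It also shows that the transverse correlations of the XXZ chain decay at least with the Luther--Peschel exponent, throughout the critical regime.
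\end{abstract}

\maketitle

\section{Introduction}

The states of the \emph{three-colour model} are the colourings of the square lattice by three colours in which neighbours have different colours. They are equivalent to configurations of square ice, whose entropy was found by Lieb \cite{li}. Baxter \cite{b1} gave each colour its own weight and computed the free energy, which is singular when the three weights are equal. Rosengren \cite{r} studied the model with domain wall boundary conditions, by introducing spectral parameters and analysing functional equations at a cubic root of unity. With equal weights, his partition function counts alternating sign matrices.

These works concern partition functions. The first question about the random colouring itself is how strongly the colours at two distant sites are correlated. For equal weights the model is the zero-temperature three-state Potts antiferromagnet, and den Nijs, Nightingale and Schick \cite{nns} predicted in 1982 that the correlation alternates in sign and decays like the distance to the power $-1/3$. The prediction is supported by Coulomb gas arguments and by simulations \cite{bh,ss}. See \cite{ps} for a survey of random colourings.

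Among the rigorous results, we mention that the associated height function is delocalized \cite{cpst}, that its variance is of logarithmic order \cite{dh}, and that there is a unique measure of maximal entropy \cite{rs}. Convergence of the six-vertex height function to the Gaussian free field is proved in \cite{dk} for $-1\le\Delta\le-1/2$, whereas square ice has $\Delta=1/2$. The limit shape of alternating sign matrices is obtained in \cite{bo}. None of these results gives the exponent. For the closely related XXZ chain, the exponents were predicted by Luther and Peschel \cite{lp}. Power laws for models of this kind have been proved near free fermion points \cite{bfm}, and derived in general from form factor expansions, under assumptions on their summation \cite{kk}. A recent account of the rigorous theory is given in \cite{ry}.

In this paper we prove the prediction of \cite{nns}, with upper and lower bounds that agree up to a constant factor, in all directions. We have not found an earlier proof that the exponent is $1/3$, even in the logarithmic sense.

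The idea is to let the imaginary part of the spectral parameter play the role of the logarithm of a length. A row of vertices with spectral parameter $u$ is unitary on one side of a strip and, after crossing, on the other side. Its norm is therefore bounded inside the strip, uniformly in its length. Together with the known ground state energy, this allows us to construct half-infinite rows. Their matrix elements solve boundary value problems in $u$, and the exponent is read off from the behaviour of the solutions as $\im u\to\infty$.

Half-infinite rows and their difference equations are well known in a non-rigorous form. They are the vertex operators of Jimbo, Miwa and Nakayashiki \cite{jmn,jm1}, and the broken rapidity lines of Baxter \cite{b3}. The integrals in Lemma \ref{ctl} are of the type introduced in \cite{jm2}. The passage from spectral bounds to decay in space follows Hastings and Koma \cite{hk}. In \S\ref{cis} we combine the cluster flips of \cite{wsk} with the duplication method of \cite{g,mm}.

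The paper is organized as follows. The models are defined in \S\ref{mds} and the results are stated in \S\ref{srs}. In \S\ref{prs} we collect properties of the Boltzmann weights and of ground states. In \S\ref{vs} we construct a vector $\psi(u)$, which describes the ground state in the presence of one defect, and compute its inner products. The half-infinite rows are studied in \S\ref{hs} and lead to the upper bounds in \S\ref{ubs}. After proving some correlation inequalities in \S\ref{cis}, we obtain the lower bound in \S\ref{lbs}.

\section{Three-colourings and the XXZ chain}\label{mds}

A \emph{three-colouring} is a map $k:\Z^2\to\Z/3\Z$ that takes different values at neighbouring sites. There is a unique translation invariant probability measure $\mu$ of maximal entropy on three-colourings; see \cite{rs}. It is the limit of the uniform measures on large even tori (Lemma \ref{ml}). With $\om=e^{2\pi i/3}$, we define
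\begin{equation}\label{gd}
G(x)=(-1)^{x_1+x_2}\,\E_\mu\,\om^{k(x)-k(0)}.
\end{equation}
By uniqueness, $\mu$ is invariant under permutations of the colours and symmetries of the lattice. Hence $G$ is real, and
$$\mu\big(k(x)=k(0)\big)=\frac13+\frac23(-1)^{x_1+x_2}G(x).$$

Along a row, the colours determine signs $\si_j=k_j-k_{j-1}=\pm1$. The transfer matrix of square ice acts on such sequences of signs. It commutes with the case $\Delta=1/2$ of the XXZ Hamiltonian \cite{b2}
\begin{equation}\label{xxz}
-\sum_j\big(\si_j^x\si_{j+1}^x+\si_j^y\si_{j+1}^y+\Delta\,\si_j^z\si_{j+1}^z\big).
\end{equation}
For $-1<\Delta<1$ we write
$$\Delta=-\cos\la,\qquad 0<\la<\pi,\qquad \ga=\pi-\la,\qquad \eta=\ga/\pi.$$
Three-colourings correspond to $\la=2\pi/3$, $\ga=\pi/3$ and $\eta=1/3$.

The only input from the Bethe ansatz is the ground state energy \cite{yy}, see also \cite{k}. On a periodic chain of even length $N$, the lowest eigenvalue of \eqref{xxz} in the sector $\sum\si_j^z=0$ is
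\begin{equation}\label{yy}
N\left(\cos\la-4\sin\la\int_0^\infty\frac{\sinh\ga x}{\sinh\pi x\cosh\la x}\,dx\right)+o(N).
\end{equation}

\section{Statement of results}\label{srs}

We write $f\asymp g$ if $f/g$ lies between two positive constants. Our main result is the following.

\begin{theorem}\label{mt}
For the uniformly random three-colouring of $\Z^2$,
$$(-1)^{x_1+x_2}\left(\mu\big(k(x)=k(0)\big)-\frac13\right)\asymp|x|^{-1/3},\qquad x\in\Z^2\setminus\{0\}.$$
\end{theorem}

The covariance of the events $k(x)=0$ and $k(y)=0$ is $\pm\frac29G(x-y)$, with the sign given by the parity of $x-y$. Summation gives the exponent of the staggered susceptibility.

\begin{corollary}
In an $n\times n$ square, let $D_n$ be the number of even sites of colour $0$ minus the number of odd sites of colour $0$. Then the variance of $D_n$ is comparable to $n^{11/3}$.
\end{corollary}

Most of the proof works for all $\la$, and gives a second result. By a \emph{ground state} of the infinite chain we mean a translation invariant state of minimal energy per site.

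\begin{theorem}\label{xt}
Let $-1<\Delta<1$ and $\eta=\arccos(\Delta)/\pi$. There is a constant $C=C(\Delta)$ such that every ground state $\vp$ of \eqref{xxz} satisfies
$$|\vp(\si_0^x\si_L^x)|\le CL^{-\eta},\qquad L\geq1.$$
\end{theorem}

This is the exponent predicted in \cite{lp}. We do not prove a matching lower bound in Theorem \ref{xt}. Nor do we prove that $|x|^{1/3}G(x)$ has a limit.

\section{Preliminaries}\label{prs}

\subsection{Boltzmann weights}

We use the notation
$$\St=\{u;\,0<\re u<\la\},\qquad \ell(u)=e^{\pi|\im u|/\la}.$$
Constants denoted $C$, and implied constants, depend only on $\la$. Let
$$\varrho_a(x)=-\frac{\sinh\ga x}{\sinh\pi x\cosh\la x},\qquad
\varrho_r(x)=-\varrho_a(x)\,\frac{\cosh(\la-\ga)x}{\cosh\pi x}.$$
We normalize the six-vertex weights as
$$a(u)=\exp\int_0^\infty\varrho_a(x)\frac{\sinh2ux}x\,dx,\quad
b(u)=\frac{a(u)\sin u}{\sin(\la-u)},\quad c(u)=\frac{a(u)\sin\la}{\sin(\la-u)},$$
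and put $r=b+c$. The classical integral
$$\log\frac{\sin\frac12(\la+u)}{\sin\frac12(\la-u)}=2\int_0^\infty\frac{\sinh2\ga x\,\sinh2ux}{x\sinh2\pi x}\,dx,\qquad|\re u|<\la,$$
has two consequences. First, $r$ is given by the same formula as $a$, with $\varrho_a$ replaced by $\varrho_r$. Second,
$$a(\la-u)=b(u),\qquad c(\la-u)=c(u).$$
In particular, $a$, $b$, $c$ are bounded on $\overline\St$ and holomorphic in a neighbourhood of it.

We also need the functions
$$F(u)=\exp\int_0^\infty\frac{\varrho_r(x)\sinh^2ux}{x\sinh2\la x}\,dx,\qquad
K(u)=\exp\int_0^\infty\frac{\varrho_a(x)\sinh^2ux}{x\sinh2\la x}\,dx.$$
They are even, real on the real axis and equal to $1$ at $0$. They are holomorphic and non-zero near $|\re u|\le2\la$ and near $|\re u|\le\la$, respectively. For $s\in i\R$,
\begin{equation}\label{fk}
F(\la+s)=r(s)F(\la-s),\qquad K(\la+s)=a(s)K(\la-s).
\end{equation}
Since $\varrho_r(0)=-\varrho_a(0)=\eta$ and $\int_0^\infty x^{-2}\sin^2tx\,dx=\pi|t|/2$, we have in these strips
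\begin{equation}\label{fka}
|F(u)|\asymp\ell(u)^{-\eta/4},\qquad|K(u)|\asymp\ell(u)^{\eta/4}.
\end{equation}

\subsection{Operators on paths}

We treat two cases together. In the \emph{colour case}, $\la=2\pi/3$ and a path is a sequence of colours $(k_0,\dots,k_n)$ with \emph{steps} $\si_j=k_j-k_{j-1}=\pm1$. In the \emph{spin case}, $\la$ is arbitrary, there is only one colour, and a path is a sequence of steps $\si_j=\pm1$. The paths of length $n$ form an orthonormal basis of a space $V_n$. All operators are required to preserve the first and last colour. An operator on some consecutive steps then acts on any longer path, and operators on disjoint sets of steps commute.

Let $X_j(u)$ act on steps $j$ and $j+1$ by
$$|\si,\si\rangle\mapsto a(u)|\si,\si\rangle,\qquad|\si,-\si\rangle\mapsto c(u)|\si,-\si\rangle+b(u)|{-\si},\si\rangle.$$
Then $X_j(0)=1$, $X_j(u)^\ast=X_j(\bar u)$ and $X_j(u)X_j(-u)=1$. Thus $X_j(u)$ is unitary for $u\in i\R$. The Yang--Baxter equation \cite{b2} reads
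\begin{equation}\label{ybe}
X_{j+1}(u-v)X_j(u)X_{j+1}(v)=X_j(v)X_{j+1}(u)X_j(u-v).
\end{equation}

Let $\cup_j:V_n\to V_{n+2}$ insert $|+,-\rangle+|-,+\rangle$ as steps $j$ and $j+1$, and let $\cap_j=\cup_j^\ast$. Then $\|\cup_j\|^2=2$, $\cap_j\cup_{j+1}=1$ and $X_j(u)\cup_j=r(u)\cup_j$. One checks directly that $\cap_2X_1(\la-u)=\cap_1X_2(u)$. By induction,
\begin{equation}\label{cr}
\cap_{n+1}X_n(\la-u_n)\dotsm X_1(\la-u_1)=\cap_1X_2(u_1)\dotsm X_{n+1}(u_n),
\end{equation}
and multiplication by $\cup_{n+2}$ gives
\begin{equation}\label{crb}
X_n(\la-u_n)\dotsm X_1(\la-u_1)=\cap_1X_2(u_1)\dotsm X_{n+1}(u_n)\cup_{n+2}.
\end{equation}

The basic object is the row $S_n(u)=X_n(u)\dotsm X_1(u)$.

\begin{lemma}\label{nl}
For $u\in\overline\St$ and all $n$, $\|S_n(u)\|\le2^{\re u/\la}$.
\end{lemma}

\begin{proof}
For $\re u=0$ the operator is unitary, and for $\re u=\la$ the bound follows from \eqref{crb}. Now apply the three lines theorem.
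\end{proof}

\begin{lemma}\label{il}
In the colour case, let $S_n^\infty$ move the first of $n+1$ steps to the last position and multiply by $\exp(-\frac{i\ga}2\si_1\sum_{j=2}^{n+1}\si_j)$. Then
$$\|S_n(it)-S_n^\infty\|\le C\big(n/\ell(it)\big)^{2/3},\qquad t>0.$$
\end{lemma}

\begin{proof}
Here $\ell(u)=e^{3|\im u|/2}$. The first pole of $\varrho_a$ in the upper half-plane is $3i/4$. Shifting the contour gives
\begin{equation}\label{aa}
a(u)=e^{-i\ga/2}\big(1+O(1/\ell(u))\big)
\end{equation}
for $\im u\geq1$ and $0\le\re u\le\la/2$. By crossing, this holds also for $\la/2\le\re u\le\la$.

The operator $\tilde S=S_n/a^n$ is a holomorphic function of $z=e^{iu}$ in $|z|<1$. At $z=0$ we have $c/a=0$ and $b/a=e^{i\ga}$, so that $\tilde S=e^{in\ga/2}S_n^\infty$. The shift $u\mapsto u+\pi$ changes the sign of $c/a$. It replaces $\tilde S$ by $\si_{n+1}\tilde S\si_1$ and so preserves the norm.

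We claim that
\begin{equation}\label{db}
\log\|\tilde S\|\le\log2+Cn/\ell(u),\qquad\im u\geq1.
\end{equation}
For $0\le\re u\le\la$ this follows from Lemma \ref{nl} and \eqref{aa}. It therefore holds on the vertical sides of the half-strip $2\pi/3\le\re u\le\pi$, $\im u\ge1$, and it is trivial on the horizontal side. In this half-strip, the harmonic function $e^{-3\im u/2}\cos\frac32(\re u-\frac{5\pi}6)$ is comparable to $1/\ell(u)$. The maximum principle gives \eqref{db}.

Thus $\|\tilde S\|\le C$ for $|z|\le n^{-2/3}/e$. In this disc the result follows from the Schwarz lemma and \eqref{aa}. Outside the disc it is trivial, since both operators are unitary.
\end{proof}

\subsection{Ground states}

Let $\mathcal A$ be the algebra of local operators on two-sided infinite paths, and let $h_j=X_j'(0)$. In terms of Pauli matrices acting on the steps,
$$h_j=\frac{\si_j^x\si_{j+1}^x+\si_j^y\si_{j+1}^y+\Delta\,\si_j^z\si_{j+1}^z+\cos\la}{2\sin\la}+2\int_0^\infty\varrho_a(x)\,dx.$$
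Differentiating Lemma \ref{nl} at $u=0$ gives $h_1+\dots+h_n\le(\log2)/\la$. Hence $\vp(h_1)\le0$ for every translation invariant state $\vp$. Formula \eqref{yy} says that the value $0$ is attained. In both cases, we may thus define a ground state as a translation invariant state with $\vp(h_1)=0$.

The ground states form a face of the compact convex set of invariant states. Each of them is therefore an average of \emph{ergodic} ground states, that is, of ground states that are extremal among invariant states. We refer to \cite{br} for this and other standard facts about states.

\begin{lemma}\label{ml}
As $N\to\infty$ through even integers, the uniform colourings of the tori
\begin{equation}\label{to}
\Z^2/\langle(N,0),(0,N)\rangle,\qquad\Z^2/\langle(N,N),(N,-N)\rangle
\end{equation}
converge to $\mu$. Moreover, there is a ground state in the colour case whose restriction to functions of the colours is the law of a row under $\mu$.
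\end{lemma}

\begin{proof}
Let $\mathsf h$ be the entropy of $\mu$. Each torus consists of four mirror images of a square $D$. The number $Z$ of colourings of $D$ is at least $e^{\mathsf h|D|}$. Let $Z(\xi)$ count those with boundary values $\xi$. Gluing four of them gives
$$\sum_\xi Z(\xi)^4\geq Z^4\,3^{-3|\partial D|}$$
colourings of the torus. By subadditivity of entropy, every limit of the torus measures has entropy at least $\mathsf h$, and so equals $\mu$.

On the first torus, the glued colourings have $\sum\si_j=0$ in each row. Hence the largest eigenvalue $\Lambda_N$ of the ice transfer matrix in this sector satisfies $\log\Lambda_N\geq N\mathsf h-O(1)$. Let $\Psi_N$ be the positive unit eigenvector. The matrix is symmetric, so it defines a stationary Markov chain of rows with marginal $\Psi_N^2$ and entropy $\log\Lambda_N$. Choosing one colour uniformly, we obtain a translation invariant colouring of a cylinder. As before, it converges to $\mu$.

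By the Perron--Frobenius theorem, $\Psi_N$ is also the lowest eigenvector of \eqref{xxz} in the sector. Tensor it with the uniform vector for the first colour. By \eqref{yy}, any limit of the resulting states on $\mathcal A$ is a ground state.
\end{proof}

\section{The vector $\psi(u)$}\label{vs}

In \S\ref{vs}--\S\ref{ubs}, $\vp$ is an ergodic ground state and $(\mathcal H,\Om)$ is its GNS representation. Inner products are antilinear in the first variable. The left shift is implemented by a unitary $\tau$, with $\tau X_j\tau^{-1}=X_{j-1}$. Ergodicity means that the only vectors fixed by $\tau$ are the multiples of $\Om$. Since distant operators commute, it follows that
\begin{equation}\label{erg}
\frac1n\sum_{j=1}^n\tau^{\pm j}B\tau^{\mp j}\to\vp(B)\quad\text{strongly}
\end{equation}
for every $B$ in the norm closure of $\mathcal A$.

Let $U(u)=\tau X_1(u)$. Then $U(u)^n=\tau^nS_n(u)$ has norm at most $2$ on $\overline\St$. By the mean ergodic theorem, the Ces\`aro means of $U(u)^n$ converge strongly to a projection $\Pi_0(u)$ onto the fixed vectors of $U(u)$, for each $u\in\overline\St$. By bounded convergence, $\Pi_0$ is holomorphic in $\St$. Its matrix elements there are the Poisson integrals of their values on $\partial\St$.

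\begin{lemma}\label{pl}
The restriction of $\Pi_0$ to $\St$ extends to a bounded holomorphic family $\Pi(u)$ of projections of rank one, defined for $|\re u|<\la$. It satisfies $\Pi(-\bar u)=\Pi(u)^\ast$ and $\Pi(0)=|\Om\rangle\langle\Om|$.
\end{lemma}

\begin{proof}
For $u\in i\R$, $U(u)$ is unitary and $\Pi_0(u)$ is self-adjoint. We can therefore apply the Schwarz reflection principle to each function $\langle\xi,\Pi_0(u)\xi\rangle$. This gives the extension. By continuity, $\Pi(0)$ is an orthogonal projection whose range is fixed by $\tau$. The rank of a continuous family of projections is constant, so it remains to show that $\Pi(0)\neq0$.

This is where the ground state energy enters. The function
$$f_n(u)=1-\re\big(2^{-u/\la}\vp(S_n(u))\big)$$
is harmonic and non-negative in $\St$. We have $f_n(0)=0$. Since $\vp(h_j)=0$, its derivative along the real axis at $0$ is $(\log2)/\la$, for all $n$. Let $0<t<u\le\la/2$. Harnack's inequality in the disc with centre $u$ and radius $u$ gives $f_n(t)\geq tf_n(u)/(2u-t)$. Letting $t\to0$, we get $f_n(u)\le2u(\log2)/\la$. Taking Ces\`aro means, we conclude that $\re\langle\Om,\Pi(u)\Om\rangle\geq1-O(u)$.
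\end{proof}

We define
$$\psi(u)=\frac{\Pi(u)\Om}{F(u)},\qquad\psi_j(u)=\tau^{1-j}\psi(u),\qquad|\re u|<\la.$$
The identities $U\Pi=\Pi U=\Pi$ give
\begin{equation}\label{tr}
\begin{aligned}
X_j(u)\psi_j(u)&=\psi_{j+1}(u),&\re u&\geq0,\\
X_j(-u)\psi_{j+1}(u)&=\psi_j(u),&\re u&\le0.
\end{aligned}
\end{equation}
One may think of $\psi_j(u)$ as the ground state with spectral parameter $u$ attached to step $j$.

\begin{proposition}\label{gp}
For $|\re u|,|\re v|<\la$,
$$\langle\psi(-\bar u),\psi(v)\rangle=F(v-u).$$
In particular, $\|\psi(u)\|^2=F(2\re u)$ is bounded, $\|\psi(u)\|=1$ on $i\R$, and $\Pi(u)=|\psi(u)\rangle\langle\psi(-\bar u)|$.
\end{proposition}

\begin{proof}
We need a second Hilbert space $\mathcal H'$. It is the completion of the space of local operators that insert two steps, with inner product $\vp(A^\ast B)$. Such an operator raises the numbers of all later steps by two. The algebra $\mathcal A$ acts on $\mathcal H'$ from the left, and the shift acts unitarily, with $\tau^{-1}\cup_j=\cup_{j+1}$. For $s\in i\R$, the operator $U'(s)=X_1(s)\tau^{-1}$ is unitary on $\mathcal H'$. Let $\Pi'(s)$ be the orthogonal projection onto its fixed vectors. By \eqref{crb} and $\cap_1X_1(s)=r(s)\cap_1$,
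\begin{equation}\label{uu}
r(s)\,\langle\Om,U(\la-s')^mU(\la-s)^n\Om\rangle=\langle\cup_1,U'(s)^{n+1}U'(s')^m\cup_1\rangle
\end{equation}
for $s,s'\in i\R$.

Take $m=0$ and average over $n$. By \eqref{fk},
$$\frac{\langle\Om,\Pi_0(\la-s)\Om\rangle}{F(\la-s)^2}=\frac{\langle\cup_1,\Pi'(s)\cup_1\rangle}{|F(\la-s)|^2}.$$
Thus $\langle\Om,\Pi_0(u)\Om\rangle/F(u)^2$ is real on both boundary lines of $\St$. It is locally bounded up to the boundary, so by reflection it extends from $\St$ to an entire function of period $2\la$. By \eqref{fka} it is $O(\ell(u)^{\eta/2})$, whereas a non-constant Fourier mode grows at least like $\ell(u)$. Hence it is constant, and Lemma \ref{pl} gives
\begin{equation}\label{ff}
\langle\Om,\Pi(u)\Om\rangle=F(u)^2.
\end{equation}

Next, let $N(u,v)=\langle\Om,\Pi_0(u)\Pi_0(v)\Om\rangle/F(u)F(v)$. Averaging \eqref{uu} over both $m$ and $n$ gives
$$N(\la-s',\la-s)=\frac{\langle\cup_1,\Pi'(s)\Pi'(s')\cup_1\rangle}{F(\la+s)F(\la-s')}.$$
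It follows that $N(v,u)=\overline{N(u,v)}$ when $\re u=\re v=\la$. The same is clear when $\re u=\re v=0$. For fixed real $t$, the argument just used therefore applies to
$$N(u,u+it)+N(u+it,u)\qquad\text{and}\qquad i\big(N(u,u+it)-N(u+it,u)\big).$$
Consequently, $N(u,u+it)$ is constant on $\St$. Letting $u\to0$ and using \eqref{ff}, we find that the constant is $F(it)$. This proves the formula for $v-u\in i\R$, and the general case follows by analytic continuation.
\end{proof}

\section{Half-infinite rows}\label{hs}

\subsection{The operators $\Phi_\pm$}

For $A\in\mathcal A$, choose $n$ so that $A$ acts on steps $-n+1,\dots,n$. We define
\begin{align*}
\Phi_+(u)A\Om&=X_0(u)X_{-1}(u)\dotsm X_{-n}(u)\,A\,\psi_{-n}(u),&0&\le\re u<\la,\\
\Phi_-(u)A\Om&=X_1(-u)X_2(-u)\dotsm X_n(-u)\,A\,\psi_{n+1}(u),&-\la&<\re u\le0.
\end{align*}
By \eqref{tr}, the right-hand sides do not depend on $n$. They are holomorphic in $u$, also in a neighbourhood of $i\R$. Reversal of paths is a symmetry of the construction, which replaces $\vp$ by another ergodic ground state and interchanges $\Phi_+(u)$ and $\Phi_-(-u)$.

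\begin{lemma}\label{bl}
The operators $\Phi_\pm(u)$ are well defined and uniformly bounded, and are isometries for $u\in i\R$. Moreover, $\Phi_\pm(0)=1$ and $\Phi_\pm(u)\Om=\psi(u)$. If $A$ acts on steps $j\geq2$ and $u\in i\R$, then
\begin{equation}\label{rv}
\|A\psi(u)\|=\|A\Om\|.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{nl}, the vector defining $\Phi_+(u)A\Om$ has norm at most $2\|A\psi_{-n}(u)\|$. For $u\in i\R$, its norm equals $\|A\psi_{-n}(u)\|$. By \eqref{erg}, the Ces\`aro means of $\|A\psi_{-n}(u)\|^2$ tend to $\|\psi(u)\|^2\|A\Om\|^2$. Now use Proposition \ref{gp}. For \eqref{rv}, note that $A$ commutes with $X_j$ for $j\le0$, so that $\Phi_+(u)A\Om=A\psi(u)$.
\end{proof}

The two operators agree on $\Om$. We now show that they almost agree on any vector of low energy. For $A$ as above, put $H_n=\sum_{|j|\le n}h_j$ and
$$\mathcal E(A)=\vp\big(A^\ast[A,H_n]\big).$$

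\begin{proposition}\label{sp}
Let $\chi=A\Om$ be a unit vector. Then $\mathcal E(A)\geq0$ and
$$\int_{-\infty}^\infty\frac{\|\Phi_+(it)\chi-\Phi_-(it)\chi\|^2}{\cosh(\pi t/\la)-1}\,dt\le C\,\mathcal E(A).$$
\end{proposition}

\begin{proof}
With $S=X_n(u)\dotsm X_{-n}(u)$, consider
$$\beta(u)=\langle\Phi_-(-\bar u)\chi,\Phi_+(u)\chi\rangle=\langle\psi_{n+1}(-\bar u),A^\ast SA\,\psi_{-n}(u)\rangle.$$
We first show that $|\beta|\le1$ in $\St$. Let $\mathbf A$ be a product of $m$ well separated translates of $A$, and let $\mathbf S$ be a row passing through all of them. Then
$$|\vp(\mathbf A^\ast\mathbf S\mathbf A)|\le2\vp(\mathbf A^\ast\mathbf A).$$
The expectation on the left has the form
$$\langle\Om,U^{j_m}YU^{j_{m-1}}\dotsm YU^{j_0}\Om\rangle,\qquad Y=\tau^nA^\ast SA\tau^{n+1}.$$
Take Ces\`aro means in all the gaps $j_0,\dots,j_m$. By Proposition \ref{gp} and \eqref{ff}, the left side tends to $|F(u)^2\beta(u)^m|$. By \eqref{erg}, the right side tends to $2$. Since $m$ is arbitrary, $|\beta(u)|\le1$.

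Clearly $\beta(0)=1$. To find $\beta'(0)$, replace $A^\ast SA$ by $SA^\ast A$ in the definition of $\beta$. By \eqref{tr} the result is $\langle\psi_{-n}(-\bar u),A^\ast A\psi_{-n}(u)\rangle$. By \eqref{rv}, this equals $1$ on $i\R$, and hence identically. Subtracting the two derivatives at $0$ gives
$$\beta'(0)=\vp([A^\ast,H_n]A)=-\overline{\mathcal E(A)}.$$
As $|\beta|\le1$ for $0\le\re u<\la$, this number is real and non-positive.

The function $1-\re\beta$ is harmonic and non-negative in $\St$. It dominates the Poisson integral of its values on $i\R$:
$$1-\re\beta(x)\geq\frac1{2\la}\int_{-\infty}^\infty\frac{\sin(\pi x/\la)\,(1-\re\beta(it))}{\cosh(\pi t/\la)-\cos(\pi x/\la)}\,dt,\qquad0<x<\la.$$
Divide by $x$ and let $x\to0$, using Fatou's lemma. Finally, by Lemma \ref{bl}, $2-2\re\beta(it)=\|\Phi_+(it)\chi-\Phi_-(it)\chi\|^2$.
\end{proof}

The inequality $\mathcal E(A)\geq0$ says that $\vp$ is a ground state for the dynamics generated by $-\sum h_j$ in the usual sense \cite{br}. This dynamics is thus implemented by a self-adjoint operator $H\geq0$ on $\mathcal H$. It commutes with $\tau$, has $\mathcal A\Om$ as a core, and satisfies $H\Om=0$ and $\langle A\Om,HA\Om\rangle=\mathcal E(A)$.

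\subsection{The exchange relation}

For $\chi\in\mathcal H$ and an operator $O$ on step $1$, let
$$\Psi_\pm(O;u)=\langle\Phi_\pm(\bar u)\chi,O\,\psi(u)\rangle,\qquad0\le\pm\re u<\la.$$
These functions are holomorphic and bounded by $C\|\chi\|\|O\|$. We define linear maps $M_\pm(s)$ on the operators on step $1$ by
$$\cap_0\,OX_0(s)=\cap_0\,M_+(s)O,\qquad\cap_1\,OX_1(s)=\cap_1\,M_-(s)O.$$
In both cases $M_\pm(s)1=r(s)$. In the spin case, $M_\pm(s)O=a(s)O$ for $O=\si_1^x$. In the colour case, $O$ is a function of the step $(k_0,k_1)$. Then $M_+(s)$ acts by the matrix
$\left(\begin{smallmatrix}c(s)&b(s)\\b(s)&c(s)\end{smallmatrix}\right)$
on each pair of steps with the same $k_1$, and $M_-(s)$ acts by this matrix on each pair with the same $k_0$.

\begin{proposition}\label{ep}
For $s\in i\R$,
$$\Psi_\pm\Big(M_\pm(s)O;\,\pm\frac{\la-s}2\Big)=\Psi_\pm\Big(O;\,\pm\frac{\la+s}2\Big).$$
\end{proposition}

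\begin{proof}
By symmetry and continuity, it is enough to treat $\Psi_+$ and $\chi=A\Om$. Let $R_L(u)=X_0(u)\dotsm X_{-L}(u)$ and
$$Z_L(O;u)=\operatorname{tr}\big(R_L(\bar u)^\ast\,O\,R_L(u)\big).$$
Here, $\operatorname{tr}Y=\sum_e\langle e|Y|e\rangle$ is the partial trace over step $-L$, where $e$ runs over the two steps that may precede step $-L+1$. The operators $Z_L$ are holomorphic in $u$ and bounded on $\overline\St$, uniformly in $L$. We prove an exchange relation for $Z_L$, and then compare $Z_L$ with $\Psi_+$.

\emph{Step 1.} Let $n=L+1$ and
$$Y(u,v)=X_n(u)X_{n+1}(v)\dotsm X_1(u)X_2(v).$$
After renumbering the steps, \eqref{cr} gives
$$Z_L(O;u)=\cap_{n+1}\,O\,Y(\la-u,u)\,\cup_1,$$
with $O$ acting on step $n+2$. By \eqref{ybe}, $X_{n+1}(u-v)Y(u,v)=Y(v,u)X_1(u-v)$. Hence
\begin{equation}\label{ze}
Z_L\Big(M_+(s)O;\frac{\la-s}2\Big)=r(s)\,Z_L\Big(O;\frac{\la+s}2\Big).
\end{equation}

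\emph{Step 2.} Let $u\in i\R$ be so small that $\|X_j(\pm u)-1\|<1/2$. We claim that
\begin{equation}\label{zl}
\vp\big(A^\ast Z_L(O;u)\big)\to\kappa(u)\Psi_+(O;u)\quad\text{in Ces\`aro mean},
\end{equation}
where $\kappa(u)$ does not depend on $A$ and $O$.

We need two observations. First, $\mathcal A\psi(u)$ is dense in $\mathcal H$. Indeed, by \eqref{tr} its closure is invariant under $\tau^{\pm1}$, so the projection onto it commutes with $\mathcal A$ and $\tau$. By ergodicity, this projection is $1$.

Second, for $B\in\mathcal A$ the operators $B_j=S_j(u)BS_j(u)^\ast$ converge in norm. Indeed, for large $j$ the operator $B_{j-1}$ commutes with $X_{j+1}$, so that
$$\|B_{j+1}-B_j\|=\|[X_{j+1},B_j-B_{j-1}]\|\le2\|X_{j+1}-1\|\,\|B_j-B_{j-1}\|.$$
Both observations also apply with $-u$ in place of $u$.

The partial trace can be written $\operatorname{tr}Y=\sum_BB^\ast YB$, with finitely many local operators $B$. To see this, let $p$ run over the paths on the steps $-L-2$, $-L-1$, $-L$, and let $e$ run over the two steps with the same final colour as $p$. Choose a path $p'$ with the same end colours as $p$ and with last step $e$, and take $B=|p'\rangle\langle p|$. The choice is possible because any two colours are joined by a path of length two.

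For large $L$, it follows that $\vp(A^\ast Z_L(O;u))$ is a finite sum of terms
\begin{equation}\label{te}
\big\langle R_L(-u)A\,\tau^{L+1}\xi,\;O\,R_L(u)\,\tau^{L+1}\xi\big\rangle,
\end{equation}
with vectors $\xi$ independent of $L$. Approximate $\xi$ by $B_-\psi(-u)$ in the first argument and by $B_+\psi(u)$ in the second, where $B_\pm\in\mathcal A$. The error is uniform in $L$. Let $\tilde B_\pm=\lim_jS_j(\pm u)B_\pm S_j(\pm u)^\ast$. Up to a term that tends to $0$, the approximation to \eqref{te} equals
$$\big\langle\Phi_+(-u)A\Om,\;\tau^{L+1}\tilde B_-^\ast\tilde B_+\tau^{-L-1}\,O\,\psi(u)\big\rangle.$$
By \eqref{erg}, its Ces\`aro limit is $\vp(\tilde B_-^\ast\tilde B_+)\Psi_+(O;u)$. For $A=O=1$ we have $\Psi_+=F(2u)\neq0$. Hence the constants converge as the approximation improves, and \eqref{zl} follows.

\emph{Step 3.} Let $\zeta_L(u)$ be the Ces\`aro means of $\vp(A^\ast Z_L(O;u))$, and let $\zeta_L^0(u)$ be the same means for $A=O=1$. The functions
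$$F(2u)\zeta_L(u)-\Psi_+(O;u)\zeta_L^0(u)$$
are holomorphic and uniformly bounded in $\St$, and continuous up to $i\R$. By Step 2, they tend to $0$ on an interval of $i\R$. By the two constants theorem, they tend to $0$ in $\St$. Choose a subsequence along which $\zeta_L^0(u)/F(2u)$ converges in $\St$, and denote the limit again by $\kappa(u)$. Along this subsequence, \eqref{zl} holds throughout $\St$.

We check that $\kappa\not\equiv0$. For small $u\in\St$ we have $X_{-L}(u)=1+O(u)$ and $\|\Om-\psi_j(u)\|=O(u)$. By Lemma \ref{nl} and \eqref{tr},
$$\vp(Z_L(1;u))=2\langle R_{L-1}(\bar u)\Om,R_{L-1}(u)\Om\rangle+O(u)=2F(2u)+O(u),$$
uniformly in $L$. Thus $\kappa(u)=2+O(u)$.

Finally, we pass to the limit in \eqref{ze}. The case $A=O=1$, together with \eqref{fk}, gives $\kappa(\frac{\la-s}2)=r(s)\kappa(\frac{\la+s}2)$. Cancelling this factor in the general case, we obtain the proposition outside a discrete set of $s$, and hence for all $s$.
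\end{proof}

\section{Upper bounds}\label{ubs}

\subsection{A spectral estimate}

The exchange relation becomes a scalar condition after pairing with a solution of the dual problem.

\begin{definition}
A \emph{test function} is a holomorphic function $O(u)$ near the strip $|\re u|\le\la/2$, with values in the operators on step $1$, such that
$$\|O(u)\|\le C\ell(u)^{-\eta/2},\qquad M_\pm(s)\,O\Big(\pm\frac{\la+s}2\Big)=O\Big(\pm\frac{\la-s}2\Big),\quad s\in i\R.$$
\end{definition}

\begin{proposition}\label{sb}
Let $O$ be a test function and let $P_E$ be the spectral projection of $H$ for the interval $[0,E]$. Then
$$\|P_E\,O(0)\Om\|\le CE^{\eta/2},\qquad E>0.$$
\end{proposition}

\begin{proof}
Let $\chi=A\Om$ be a unit vector and put $\phi_\pm(u)=\Psi_\pm(O(u);u)$. Then $\phi_\pm(0)=\langle\chi,O(0)\Om\rangle$, and $\phi_\pm$ decays exponentially as $|\im u|\to\infty$. By Proposition \ref{ep}, $\phi_\pm(\pm\la/2+it)$ is even in $t$.

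Integrate $\phi_\pm(u)\cot(\pi u/\la)$ around the strip $0\le\pm\re u\le\la/2$, indented at $0$. On the outer boundary the integrand is odd in $t$, so that line does not contribute. Combining the two strips gives
$$2\la\,|\langle\chi,O(0)\Om\rangle|=\left|\int_{-\infty}^\infty\big(\phi_+(it)-\phi_-(it)\big)\coth(\pi t/\la)\,dt\right|.$$
Hence, with $\delta(t)=\|\Phi_+(it)\chi-\Phi_-(it)\chi\|$,
$$|\langle\chi,O(0)\Om\rangle|\le C\int_{-\infty}^\infty\delta(t)\,\ell(it)^{-\eta/2}\,|\coth(\pi t/\la)|\,dt.$$
Let $R\geq2$. Where $\ell(it)>R$, we use $\delta\le2$. On the remaining interval, we use the Cauchy--Schwarz inequality and Proposition \ref{sp}. Since $\eta<1$, the result is
$$|\langle\chi,O(0)\Om\rangle|\le CR^{-\eta/2}+C\langle\chi,H\chi\rangle^{1/2}R^{(1-\eta)/2}.$$
This extends to all unit vectors $\chi$ in the domain of $H$. For $E\le1/2$, take $R=1/E$ and $\chi$ in the range of $P_E$. For larger $E$ there is nothing to prove.
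\end{proof}

\subsection{Test functions}

In the spin case, \eqref{fk} and \eqref{fka} show that
\begin{equation}\label{st}
O(u)=\si_1^x/K(2u)
\end{equation}
is a test function. The colour case requires an integral.

\begin{lemma}\label{ctl}
In the colour case, there are test functions with $O(0)=\om^{k_0}-\om^{k_1}$ and with $O(0)=\om^{-k_0}-\om^{-k_1}$.
\end{lemma}

\begin{proof}
If $O(u)$ is a test function, then so is its complex conjugate $\overline{O(\bar u)}$. It is therefore enough to treat the second operator. Recall that $\ga=\la/2=\pi/3$. Let
$$w(x)=\frac1{\sin\frac34(x-\ga)\,\sin\frac34(x-2\ga)}.$$
This function has period $2\la=4\ga$ and simple poles at $\{\ga,2\ga\}+4\ga\Z$. With $x=z+s/2$ and $y=z-s/2$, define
\begin{align*}
I(k,k+1;s)&=\om^{-k}\int_{\re x=3\ga/2}\sin(y-\ga)\,w(x)w(y)\,e^{iz}\,dz,\\
I(k,k-1;s)&=-\om^{-k}\int_{\re y=3\ga/2}\sin(x+\ga)\,w(x)w(y)\,e^{iz}\,dz,
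\end{align*}
where the lines are oriented upwards. We regard $I(s)$ as a function of the step $(k_0,k_1)$.

The function $\sin(y-\ga)w(y)$ has no poles in $-3\ga<\re y<2\ga$, and $\sin(x+\ga)w(x)$ has none in $\ga<\re x<6\ga$. Hence $I$ is holomorphic near the strip $0\le\re s\le2\la$. In this strip, the first integrand is at most
$$Ce^{-|\im y|/2}\,e^{-3|\im x|/2}\,e^{(|\im x|+|\im y|)/2}=Ce^{-|\im x|}.$$
The second is at most $Ce^{-|\im y|}$. Thus $I$ is bounded.

The substitution $(x,y)\mapsto(y+2\la,x)$ replaces $z$ by $z+\la$ and $s$ by $2\la-s$. It gives
\begin{equation}\label{ic}
I(k+1,k;2\la-s)=-I(k,k+1;s).
\end{equation}
For $s\in i\R$ the two contours coincide, and $w(x)w(y)$ is even in $s$. The elementary identity
$$\sin\la\,\sin\Big(z\mp\frac{\la-s}2\Big)-\sin s\,\sin\Big(z\pm\frac{\la-s}2\Big)=\sin(\la-s)\sin\Big(z\mp\frac{\la+s}2\Big)$$
then shows that $M_-(s)I(-s)=a(s)I(s)$. By \eqref{ic}, we also have $M_+(s)I(2\la+s)=a(s)I(2\la-s)$. In view of \eqref{fk} and \eqref{fka},
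$$O(u)=I(\la+2u)/K(2u)$$
is a test function.

It remains to compute $I(\la)$. For $s=\la$, the product $w(x)w(y)$ is a non-zero multiple of $1/\sin3z$. Hence $I(k,k+1;\la)$ is a non-zero multiple of
$$\om^{-k}\int_{\re z=\ga/2}\frac{\sin(z-2\ga)\,e^{iz}}{\sin3z}\,dz.$$
The integrand changes sign under $z\mapsto z-\pi$. The integral is therefore $\pi i$ times the sum of the residues at $0$ and $-2\ga$, and this sum is $-\frac13(1-\om^{-1})\sin\ga$. Together with \eqref{ic}, this shows that $O(0)$ is a non-zero multiple of $\om^{-k_0}-\om^{-k_1}$.
\end{proof}

\subsection{Decay of correlations}

\begin{proposition}\label{dp}
Let $W$ be $\si_1^x$ in the spin case, and the real or imaginary part of $\om^{k_0}-\om^{k_1}$ in the colour case. Let $W_L$ be its translate by $L\geq1$ steps. Then $|\vp(W_LW)|\le CL^{-\eta}$ for every ground state $\vp$.
\end{proposition}

\begin{proof}
We may assume that $\vp$ is ergodic. Put $\nu_L([0,E])=\langle W_L\Om,P_EW\Om\rangle$. Since $\tau$ commutes with $H$, $|\nu_L|\le\nu_0$. By Proposition \ref{sb}, \eqref{st} and Lemma \ref{ctl}, $\nu_0([0,E])\le CE^\eta$.

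Let $W(t)=e^{itH}We^{-itH}$. The interaction has finite range, so the Lieb--Robinson bound \cite{lr} applies. It gives $v,\epsilon>0$ such that $\|[W_L,W(t)]\|\le C|t|e^{-\epsilon L}$ for $|t|\le vL$ and large $L$. The odd part in $t$ of $\vp([W_L,W(t)])$ is $2i\int\sin(Et)\,d\re\nu_L(E)$.

Let $f$ be a smooth even function supported in $[-1,1]$ and equal to $1$ near $0$. Then
$$\int_{-\infty}^\infty f\Big(\frac t{vL}\Big)\frac{\sin Et}{\pi t}\,dt=1+O\Big(\frac1{1+LE}\Big),\qquad E\geq0.$$
We integrate this against $\re\nu_L$, whose total mass is $\vp(W_LW)$. The result is
$$|\vp(W_LW)|\le CLe^{-\epsilon L}+C\int\frac{d\nu_0(E)}{1+LE}\le CL^{-\eta}.\qedhere$$
\end{proof}

In the spin case, this proves Theorem \ref{xt}. In the colour case, we apply it to the state in Lemma \ref{ml} and add the two choices of $W$. Writing $G(L)=G(L,0)$, we obtain
\begin{equation}\label{ub}
|G(L-1)+2G(L)+G(L+1)|\le CL^{-1/3}.
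\end{equation}

\section{Correlation inequalities}\label{cis}

The following inequalities allow us to compare $G$ at different points.

\begin{proposition}\label{cp}
The function $G$ has the following properties:
\begin{enumerate}
\item[(i)] $G(x)\geq0$;
\item[(ii)] $G(x)\le\sum_{|y-x|=1}G(y)$ for $x\neq0$;
\item[(iii)] if $\bar y$ is the mirror image of $y$ in a horizontal, vertical or diagonal line through lattice sites, and $0$ and $y$ are on the same side of this line, then $G(y)\geq G(\bar y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{ml}, we may work on one of the tori \eqref{to}. Each colouring is the reduction modulo $3$ of exactly two functions $\theta$ with values in $\Z/6\Z$ and increments $\pm1$. In these terms,
$$G(x-y)=\E\cos\tfrac\pi3(\theta_x-\theta_y).$$

We use the following observation. Declare some edges of a finite graph to be \emph{active}. Let $p$ be uniform among the functions to $\Z/6\Z$ whose increments are $\pm1$ on active edges and $0$ on the other edges. We may also require that $p\in\{0,3\}$ on a given set of sites. On each connected component of $\{p\notin\{0,3\}\}$, the function $\sin\frac\pi3p$ is constant, with value $\pm\sqrt3/2$. The sign of $p$ can be changed on each component independently. Hence
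\begin{equation}\label{fl}
\E\big(\sin\tfrac\pi3p_x\,\sin\tfrac\pi3p_y\big)=\tfrac34\,\mathbb P(x\text{ and }y\text{ lie in one component})\geq0.
\end{equation}
If there is no requirement on a set of sites, the law of $p$ is invariant under addition of constants. Then $\E\cos\frac\pi3(p_x-p_y)$ is twice \eqref{fl}. Taking all edges active gives (i). It also gives (ii), since a path from $0$ to $x$ passes through a neighbour of $x$.

For (iii), use the first torus for a horizontal or vertical line, and the second for a diagonal line. The reflection fixes two circles, which cut the torus into two cylinders. Folding identifies $\theta$ with a pair $(\theta,\theta')$ of functions on one cylinder that agree on its boundary. We write
$$\theta=p+q,\qquad\theta'=p-q,$$
where on each edge one of $p$ and $q$ has increment $\pm1$ and the other has increment $0$, and $q\in\{0,3\}$ on the boundary.

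Each pair $(\theta,\theta')$ has exactly two such representations. Indeed, the increments of $q$ must be half the differences of the increments $\pm1$ of $\theta$ and $\theta'$. These numbers sum to zero around each face and along a boundary circle, so they can be integrated. The solution is then unique up to adding $3$ to both $p$ and $q$.

Thus we may take $(p,q)$ uniform. For $x$ and $y$ in the cylinder, expanding $\re\big((e^{\pi i\theta_x/3}-e^{\pi i\theta_x'/3})(e^{-\pi i\theta_y/3}-e^{-\pi i\theta_y'/3})\big)$ in two ways gives
$$G(x-y)-G(x-\bar y)=2\,\E\big(\sin\tfrac\pi3q_x\,\sin\tfrac\pi3q_y\,\cos\tfrac\pi3(p_x-p_y)\big).$$
Condition on the set of edges where $p$ changes. Then $p$ and $q$ are independent, and each is of the type considered above. Both factors therefore have non-negative expectation.
\end{proof}

By (i) and \eqref{ub},
\begin{equation}\label{ubb}
0\le G(L)\le CL^{-1/3},\qquad L\geq1.
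\end{equation}
Special cases of (iii) are
\begin{align*}
G(m,n)&\geq G(m+2,n),&m&\geq0,\\
G(m,n)&\geq G(m+1,n\pm1),&m\pm n&\geq0.
\end{align*}
With the symmetries of the lattice, they give
\begin{equation}\label{ax}
G(x_1+x_2)\le G(x)\le\max\big(G(x_1),G(x_1-1)\big)
\end{equation}
for $0\le x_2\le x_1$, $x_1\geq1$. Together with (ii), they also give $G(L)\le4G(L-1)$. Hence
\begin{equation}\label{mo}
G(L)\le4G(L'),\qquad0\le L'\le L.
\end{equation}

\section{The lower bound}\label{lbs}

By Proposition \ref{gp}, we know the overlap of $\psi(it)$ and $\psi(-it)$ exactly. By Lemma \ref{il}, on distances shorter than $\ell(it)$ these two vectors are transported with opposite phases. The relative phase is the one whose expectation is $G$. We now turn this into a lower bound.

We work in the colour case. Fix $t>0$, write $\ell=\ell(it)$, and let $\vp$ be an ergodic ground state. For a sign $\si$ and a local function $A$ of $\si_2,\si_3,\dots$, put
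$$\Lambda_\si(A)=\langle\psi(-it),\,\mathbf 1_{\si_1=\si}\,A\,\psi(it)\rangle,\qquad\|A\|_\vp=\|A\Om\|.$$
By \eqref{rv}, $|\Lambda_\si(A)|\le\|A\|_\vp$. By Proposition \ref{gp} and \eqref{fka},
\begin{equation}\label{ov}
|\Lambda_+(1)+\Lambda_-(1)|=F(2it)\asymp\ell^{-1/6}.
\end{equation}

Let $A^{(m)}$ be the translate of $A$ by $m$ steps to the right. It commutes with $S_m$. By \eqref{tr},
$$\Lambda_\si(A)=\big\langle\psi(-it),\,S_m(it)^{\mathsf T}\,\mathbf 1_{\si_{m+1}=\si}\,S_m(it)\,A^{(m)}\psi(it)\big\rangle,$$
where $\mathsf T$ denotes the transpose. If $S_m(it)$ is replaced by $S_m^\infty$, the operator in front of $A^{(m)}$ becomes $\mathbf 1_{\si_1=\si}D_m$, where
$$D_m=\exp\Big(-\frac{\pi i}3\,\si\sum_{j=2}^{m+1}\si_j\Big).$$
Lemma \ref{il} and \eqref{rv} therefore give
$$|\Lambda_\si(A)-\Lambda_\si(D_mA^{(m)})|\le C(m/\ell)^{2/3}\|A\|_\vp.$$

We apply this to $A_m=\frac1m\sum_{j=0}^{m-1}D_j$, which satisfies
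$$A_1=1,\qquad A_{2m}=\tfrac12\big(A_m+D_mA_m^{(m)}\big).$$
If $n$ is a power of $2$, summation over $m=1,2,4,\dots,n/2$ gives
\begin{equation}\label{ts}
|\Lambda_\si(1)|\le\|A_n\|_\vp+C\sum_m(m/\ell)^{2/3}\|A_m\|_\vp.
\end{equation}

Now add \eqref{ts} for the two values of $\si$ and use \eqref{ov}. Then average over the ergodic components of the ground state in Lemma \ref{ml}. By Jensen's inequality, the average of $\|A_m\|_\vp$ is at most $\alpha_m$, where
$$\alpha_m^2=\E_\mu|A_m|^2=\frac1{m^2}\sum_{i,j=0}^{m-1}G(i-j).$$
By \eqref{ubb}, $\alpha_m\le Cm^{-1/6}$. We conclude that
$$\ell^{-1/6}\le C\alpha_n+Cn^{1/2}\ell^{-2/3}.$$
Choose $t$ so that $\ell=Rn$, with a constant $R$ so large that the last term is at most half the left side. Then $\alpha_n\geq n^{-1/6}/C$, and consequently
$$\sum_{L=0}^{n-1}G(L)\geq n^{2/3}/C.$$

By \eqref{ubb}, there is $\epsilon>0$ such that, for large $n$, the terms with $L<\epsilon n$ contribute at most half of this lower bound. Hence $G(L)\geq n^{-1/3}/C$ for some $L\geq\epsilon n$. By \eqref{mo}, the same bound holds for all $L\le\epsilon n$, with another constant. Since $n$ is an arbitrary large power of $2$,
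$$G(L)\asymp L^{-1/3},\qquad L\geq1.$$
Finally, \eqref{ax} and the symmetries of the lattice give $G(x)\asymp|x|^{-1/3}$ for all $x\neq0$. This completes the proof of Theorem \ref{mt}.

\end{document}
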